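\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathscr I}
\newcommand{\cut}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\Ob}{\mathcal O}
\newcommand{\MC}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\epsilon}
\newcommand{\bg}{\bar g}
\newcommand{\bS}{\overline S}
\newcommand{\bSig}{\overline\Sigma}
\newcommand{\bM}{\overline M}
\newcommand{\tM}{\widetilde M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1}:}

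\begin{document}
\title[Prescribed mean curvature and null infinity]{Spacelike hypersurfaces of prescribed mean curvature\\ spanning a cut of null infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for spacelike hypersurfaces of prescribed mean curvature with boundary on an arbitrary smooth cut of null infinity, in curved spacetimes of dimension $n+1\geq3$. No symmetry, smallness or field equation is assumed. In asymptotically flat spacetimes which are complete and satisfy the strong energy condition, every cut bounds exactly one hypersurface of given positive constant mean curvature, and these hypersurfaces foliate the past of null infinity. Solutions are of class $C^{n,\alpha}$ up to infinity. For constant mean curvature in four-dimensional vacuum, they are smooth there if and only if the cut is a critical point of the $L^2$ norm of its shear.
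\end{abstract}

\maketitle

\section{Introduction}

A hyperboloidal slice is a spacelike hypersurface which runs out to future null infinity and traces on it a closed cross-section, called a cut. The model is the hyperbolic space $\mathbb H^n$ in the Lorentz-Minkowski space $\mathbb L^{n+1}$. In general relativity such slices serve to follow outgoing radiation, and they are commonly taken of constant mean curvature. This gauge decouples the constraint equations \cite{ACF,AC} and underlies the evolution schemes of \cite{MR,BSB}. Whether an asymptotically flat spacetime does contain such a slice through a given cut is a question that goes back to Goddard \cite{Go}; see also \cite{ES}.

Boundaries at finite distance are well understood. The Dirichlet problem was solved by Bartnik and Simon \cite{BS} in $\mathbb L^{n+1}$, and by Gerhardt \cite{Ge} and Bartnik \cite{Ba84,Ba88} in curved spacetimes. Bonheure and Iacopetti \cite{BI} considered radial graphs over bounded domains of $\mathbb H^n$, with a prescribed curvature which is positive and monotone along rays, and asked whether these two restrictions can be lifted.

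For boundaries at null infinity there is a complete theory in flat space, due to Treibergs \cite{Tr}, Choi and Treibergs \cite{CT}, and Bonsante, Seppi and Smillie \cite{BSS}. We refer also to \cite{St}, and to \cite{BD,CIM} for entire radial graphs. Much less is known in the presence of curvature. Andersson and Iriondo \cite{AI} obtained complete slices of constant mean curvature in asymptotically Schwarzschild spacetimes satisfying an interior condition. In the Schwarzschild spacetime, Li, Shi and Tam \cite{LST1} constructed a solution near any smooth cut, Lipschitz up to infinity, and they showed in \cite{LST2} that $C^4$ regularity forces a fourth order equation on the cut. We know of no result covering general cuts of radiating spacetimes.

\medskip

Our setting is the following. Let $n\geq2$, let $(\tM,\bg)$ be a smooth connected globally hyperbolic spacetime of dimension $n+1$, and let $x\in C^\infty(\tM)$. The physical spacetime $(M,g)$, which we take connected, and its null infinity $\I$ are
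$$M:=\{x>0\},\qquad g:=x^{-2}\bg,\qquad \I:=\{x=0\},\qquad \bM:=M\cup\I .$$
We only require that the $\bg$-gradient $\bar\nabla x$ be null and future-directed along $\I$. Its integral curves in $\I$ are the generators. A \emph{cut} is a compact smooth hypersurface of $\I$ which every generator crosses once, transversally. The mean curvature of a spacelike hypersurface of $(M,g)$ is $\frac1n\operatorname{div}\nu$, where $\nu$ is the future unit normal. Thus $\mathbb H^n$ has mean curvature $1$.

\begin{definition}
A \emph{weak slice} is a compact achronal topological hypersurface with boundary $\bSig\subset\bM$ such that $\cut:=\bSig\cap\I$ is a cut, every component of $\bSig$ meets $\cut$, and $\partial\bSig=\cut\cup\Gamma$, where the \emph{inner boundary} $\Gamma\subset M$ is compact and possibly empty. We write $\Sigma:=\bSig\cap M$. A \emph{slice} is an acausal weak slice which is smooth and $\bg$-spacelike up to the boundary. Given $H\in C^\infty(\bM)$, an \emph{$H$-slice} is a weak slice whose interior is smooth, spacelike and of mean curvature $H$.
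\end{definition}

We denote by $D=D^+\cup D^-$ the domain of dependence in $\tM$ and by $d$ the Lorentzian distance of $g$. The strong energy condition means $\Ric_g(v,v)\geq0$ for all timelike $v$. Our main result is an existence theorem.

\begin{theorem}\label{teoexist}
Let $\bS$ be a slice and let $H\in C^\infty(\bM)$ be positive on $\I$. Assume one of the following conditions:
\begin{itemize}
\item[i)] $D(\bS)$ is compact;
\item[ii)] $D^-(\bS)$ is compact, the strong energy condition holds, and there is $\ell>0$ such that the future unit normal geodesics of $S$ are defined on $[0,\ell]$ and $H(q)\,d(S,q)>1$ whenever $d(S,q)>\ell$.
\end{itemize}
Then $D(\bS)$ contains an acausal $H$-slice with boundary $\partial\bS$. If $H$ is constant and the strong energy condition holds, it is the only $H$-slice with this boundary.
\end{theorem}

Condition i) is the hypothesis of Bartnik's theorem \cite{Ba88}, now read in the conformal completion. It holds for a thin collar of any cut (Remark \ref{remacausal}), so that existence near infinity is unconditional. It also holds in the Schwarzschild exterior when $\Gamma$ surrounds the horizon. For constant $H$, the last requirement in ii) just asks the normal geodesics to survive for the time $1/H$, and $S$ may enter a black hole.

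The function $H$ need not be monotone and may change sign. For instance, let $M=\mathbb L^{n+1}$ and $S=\mathbb H^n$, so that $d(S,q)=|q|-1$ in the future of $S$, where $|q|$ is the Lorentzian modulus. If $H\in C^\infty(\bM)$ is positive on $\I$ and $\liminf_{|q|\to\infty}|q|H(q)>1$ inside the light cone, then ii) holds, and we obtain an entire radial graph of mean curvature $H$ asymptotic to the cone.

The second result describes all solutions at infinity. It uses the adapted coordinates $(u,x,\theta)$ of Sect. 3, in which $u$ is a retarded time and $\cut=\{u=x=0\}$.

\begin{theorem}\label{teoreg}
Let $H\in C^\infty(\bM)$ be positive on $\I$. Near its cut $\cut$, every $H$-slice is a graph $u=\phi(x,\theta)$ with
\begin{equation}\label{expansion}
\phi=\frac{x}{2H^2|_\cut}+\phi_2x^2+\dots+\phi_nx^n+\Ob\,x^{n+1}\log x+\phi_{n+1}x^{n+1}+O(x^{n+3/2}).
\end{equation}
The coefficients are smooth on $\cut$, and the remainder estimate is stable under $x\partial_x$ and $\partial_\theta$. In particular, the slice is $\bg$-spacelike and $C^{n,\alpha}$ up to $\cut$ for all $\alpha<1$. If $\Ob\equiv0$ it is $C^\infty$ up to $\cut$. Otherwise it is not $C^{n+1}$.
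\end{theorem}

In complete spacetimes the hypotheses of Theorem \ref{teoexist} are automatic, and the constant mean curvature gauge exists globally.

\begin{theorem}\label{teofol}
Assume that $(M,g)$ is causally geodesically complete, satisfies the strong energy condition and admits a slice without inner boundary. Let $H>0$ be a constant. Then every cut bounds exactly one $H$-slice without inner boundary. If $(\cut_s)_{s\in\R}$ is a smooth foliation of $\I$ by cuts, the corresponding hypersurfaces $\Sigma_s$ form a smooth foliation of an open subset of $M$ containing $I^-(\I)$.
\end{theorem}

Finally we compute $\Ob$ in the physical case. Recall that, in Bondi-Sachs coordinates, a cut carries a trace-free tensor $\sigma_{AB}$ on the round sphere, its shear, and that $N_{AB}=\partial_u\sigma_{AB}$ is the news tensor (see Sect. 8).

\begin{theorem}\label{teolog}
Let $n=3$ and let $H>0$ be a constant. Assume that the cuts are spheres and that $g$ is Ricci flat near $\I$. Then, in Bondi-Sachs coordinates,
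\begin{equation}\label{obstruction}
\Ob=\frac{1}{32H^4}\left(2D^AD^B\sigma_{AB}-\sigma^{AB}N_{AB}\right).
\end{equation}
Consequently, an $H$-slice is smooth up to $\I$ if and only if its cut is a critical point of $E(\cut):=\int_{\mathbb S^2}|\sigma|^2$.
\end{theorem}

Where $\sigma$ vanishes identically in some Bondi frame, as in the Minkowski and Kerr spacetimes, $E$ is a nonnegative quadratic form, so only the shear-free cuts are critical. Hence the regularity in Theorem \ref{teoreg} is optimal for $n=3$. Moreover $E$ is constant along a family of critical cuts. Thus a constant mean curvature foliation issuing from such a region stays $C^4$ at infinity only as long as its cuts stay shear-free. Logarithmic terms of this kind were met in the formal expansions of \cite{BSB}. The variational form of the obstruction parallels a known feature of the singular Yamabe problem \cite{Gr}.

\medskip

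The proof exhausts $\bS$ by compact domains and uses two theorems of Bartnik, recalled in Sect. 2. A similar scheme appears in \cite{AI,LST1}, and in \cite{CG} for a timelike conformal boundary. Since $\I$ is null, causality alone does not keep the approximate solutions attached to the cut. We prevent them from sliding along $\I$ by barriers which rise to any prescribed height within an arbitrarily thin neighborhood of $\I$ (Proposition \ref{propupper}). They use no information on the interior and no asymptotic symmetry. Barriers from the same family then give the first term of \eqref{expansion}, and a rescaling turns the interior gradient estimate into an estimate up to infinity. From there we follow the usual method for uniformly degenerate equations \cite{Ma,AC}.

We do not study regularity at the inner boundary. It would also be interesting to allow conformal completions which are not smooth.

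\medskip

Sect. 2 contains preliminaries. In Sect. 3 we write the equation near $\I$, and Sect. 4 is devoted to the a priori estimates. Theorems \ref{teoreg}, \ref{teoexist}, \ref{teofol} and \ref{teolog} are proved, in this order, in Sects. 5--8.

\section{Notation and preliminary results}

Causal notions refer to $(\tM,\bg)$, and we use standard causality theory as in \cite{HE}. In particular, $D^\pm$ of a compact acausal set is closed. Future timelike curves cross $\I$ only from $M$ to $\{x<0\}$. Hence $M$ is a past set, $(M,g)$ is globally hyperbolic, and a causal curve with both ends on $\I$ is part of a generator. It follows that cuts are acausal.

Fix a complete future timelike vector field $T$ on $\tM$. We call its integral curves $T$-lines, and we let $\pi$ be the projection onto the manifold of $T$-lines. Unless otherwise stated, graphs are taken along $T$. Achronal graphs contained in a fixed compact set are uniformly Lipschitz.

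\begin{remark}\label{remproj}
If $\bSig$ is a weak slice, $\pi$ maps it homeomorphically onto its image. By invariance of domain, its interior projects onto a union of components of the complement of $\pi(\partial\bSig)$. Since $\Sigma\cap I^-(\cut)=\emptyset$, the $T$-line through a point of $\Sigma$ close to $\cut$ meets $\I$ after $\cut$. So $\pi(\bSig)$ fills this side of $\pi(\cut)$ and not the other. Therefore weak slices with the same boundary have the same projection.
\end{remark}

\begin{remark}\label{remacausal}
The causal relation is closed, and by strong causality nearby points of a uniformly spacelike graph are not causally related. Hence a thin spacelike collar of a cut $\cut$ is acausal, and so is a small Lipschitz perturbation of a compact acausal spacelike $C^1$ hypersurface. The domain of dependence of a thin collar projects onto the collar and avoids $I^\pm(\cut)$, so it is compact.
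\end{remark}

\begin{theorem}[R. Bartnik {\cite[Theorems 4.1 and 3.1]{Ba88}}]\label{teobartnik}
Let $H$ be a smooth function on a globally hyperbolic spacetime with metric $g$.
\begin{itemize}
\item[a)] Let $S'$ be a compact acausal spacelike hypersurface with boundary such that $D(S')$ is compact. Then $D(S')$ contains an achronal graph over $S'$, with boundary $\partial S'$, whose interior is smooth, spacelike and of mean curvature $H$.
\item[b)] Let $\tau$ be a smooth function with timelike gradient on a compact set $K$. Let $\Sigma$ be a smooth spacelike hypersurface without boundary, of mean curvature $H$, such that $\Sigma\cap\{\tau\geq0\}$ is a compact subset of $K$. Then $|g(\nu,T)|\leq c$ on $\Sigma\cap\{\tau\geq\delta\}$. The constant depends only on $\delta>0$, on lower bounds for $|g(\nabla\tau,\nabla\tau)|$ and $|g(T,T)|$ on $K$, and on bounds on $K$ for $g,g^{-1},T,H,\tau$ and finitely many of their derivatives.
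\end{itemize}
\end{theorem}

The next two lemmas are also essentially in \cite{Ba88}. We derive them in the form we need. Note that a causal curve joining two points of an achronal graph is an unbroken null geodesic. Each of its points lying over the domain of the graph belongs to the graph, since it can be neither above nor below.

\begin{lemma}\label{lemconv}
Let $g_j\to g$ and $H_j\to H$ smoothly. Let $\Sigma_j$ be smooth $g_j$-spacelike graphs of mean curvature $H_j$ over a fixed open set, converging locally uniformly to an achronal graph $\Sigma$. Suppose that $\Sigma$ contains no past null segment issuing from $p\in\Sigma$, or no future one. Then, near $p$, $\Sigma$ is smooth and spacelike and the convergence is smooth.
\end{lemma}

\begin{proof}
Consider the first case and work in a small convex neighborhood of $p$, where $J^-(p)\cap\Sigma=\{p\}$. If $p'\in I^+(p)$ is close to $p$, then $J^-(p')\cap\Sigma$ is compact. Set $2\delta:=d(p,p')$ and $\tau:=d(\cdot,p')-\delta$. For large $j$ the sets $\Sigma_j\cap\{\tau\geq0\}$ are compact, and lie in a fixed compact subset of $I^-(p')$ on which $\tau$ is smooth with $g_j$-timelike gradient. By Theorem \ref{teobartnik} b) the equations of the $\Sigma_j$ are uniformly elliptic near $p$. The interior estimates of \cite[Chapters 13 and 6]{GT} conclude the proof.
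\end{proof}

\begin{lemma}\label{lemnonull}
Let $\bSig$ be a weak slice with acausal boundary. Suppose that, near each interior point, it is a uniform limit of smooth spacelike graphs of mean curvature $H$. Then it is an acausal $H$-slice.
\end{lemma}

\begin{proof}
Suppose that $\bSig$ contains a null segment, and extend it maximally within the compact set $\bSig$. No past null segment of $\bSig$ issues from its past endpoint: an unbroken continuation contradicts maximality, and a broken one achronality. If this endpoint were interior, $\Sigma$ would be spacelike there by Lemma \ref{lemconv}, which is absurd. The same applies to the future endpoint. So both lie on $\partial\bSig$, against the hypothesis. Hence there are no null segments, and Lemma \ref{lemconv} applies at every interior point. Finally, a causal curve between two points of $\bSig$ would have an interior endpoint, near which it would be a null segment of $\bSig$.
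\end{proof}

We also recall a consequence of the second variation formula under the strong energy condition. Let a timelike geodesic of length $L$ maximize the distance from a point, respectively from a spacelike hypersurface of mean curvature $H_->0$, to a spacelike hypersurface in its future, the endpoints being interior. Then the mean curvature $H_+$ of the latter at the endpoint satisfies
\begin{equation}\label{secondvar}
H_+\leq\frac1L,\qquad\text{respectively}\qquad H_+\leq\frac{H_-}{1+LH_-}.
\end{equation}
To see this, use parallel normal fields multiplied by $t$, respectively by $1+tH_-$, where $t$ is arc length.

\section{Derivation of the equation}

We are free to replace $(x,\bg)$ by $(e^\omega x,e^{2\omega}\bg)$. The squared norm of $dx$ then becomes
\begin{equation}\label{change}
\bg^{-1}(dx+x\,d\omega,\,dx+x\,d\omega).
\end{equation}
Let $\cut$ be a cut. Coordinates $(u,x,\theta)$, with $\theta\in\cut$, are called \emph{adapted} if $\cut=\{u=x=0\}$ and
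\begin{equation}\label{adapted}
\bg^{uu}=\bg^{uA}=0,\qquad \bg^{ux}=1+O(x),\qquad \bg^{xA}=O(x),\qquad \bg^{xx}=O(x^2).
\end{equation}
Capital indices refer to $\theta$, and $i,j$ to $(x,\theta)$.

\begin{lemma}\label{lemcoord}
Adapted coordinates exist near any compact subset of $\I$. Given adapted coordinates, we can arrange $\bg^{xx}=O(x^3)$ by multiplying $x$ by a factor $1+O(x)$.
\end{lemma}

\begin{proof}
Write $\bg^{-1}(dx,dx)=2\kappa x$ and solve $\bar\nabla x(\omega)=-\kappa$ along the generators. By \eqref{change} we may assume $\bg^{xx}=O(x^2)$. On $\I$, let $\theta$ be constant on the generators, and define $u$ by $\bar\nabla x(u)=1$, $u|_\cut=0$. There is a unique null covector extending $du|_{T\I}$, and its product with $dx$ is $1$. So the Cauchy problem for $\bg^{-1}(du,du)=0$ is non-characteristic, and it extends $u$ off $\I$. Extending $\theta$ to be constant along $\bar\nabla u$, we get \eqref{adapted}. For the last claim take $\omega=kx$ in \eqref{change}, with $2\partial_uk=-x^{-2}\bg^{xx}$ on $\I$.
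\end{proof}

On $\I$ we have $\bg=2\,du\,dx+\gamma_{AB}\,d\theta^Ad\theta^B$, with $\gamma$ positive definite. The vector $-\partial_x$ is future null. Following it to $\I$, and then following a generator, we see that
\begin{equation}\label{pastcut}
\{u<0,\ x>0\}\subset I^-(\cut).
\end{equation}

Let $F=u-\phi(x,\theta)$, with $\phi_x>0$ and $Q:=-\bg^{-1}(dF,dF)>0$. The level sets of $F$ have future $\bg$-unit normal $\bar\nu=-Q^{-1/2}\bar\nabla F$, and $\nu=x\bar\nu$. Their mean curvature in $(M,g)$ is therefore
\begin{equation}\label{meancurv}
\MC[\phi]=\frac xn\operatorname{div}_{\bg}\bar\nu-\bar\nu(x)=x\,A^{ij}\phi_{ij}+B,\qquad A^{ij}=\frac{\bg^{ij}+\bar\nu^i\bar\nu^j}{n\,Q^{1/2}}.
\end{equation}
Here $A^{ij}$ and $B$ are smooth functions of $(u,x,\theta,D\phi)$ up to $x=0$, and $(A^{ij})$ is positive definite. By \eqref{adapted},
\begin{equation}\label{atscri}
Q=2\phi_x-\gamma^{AB}\phi_A\phi_B,\qquad B=Q^{-1/2},\qquad A^{xx}=\tfrac1nQ^{-3/2}\qquad\text{at }x=0.
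\end{equation}
We shall use the usual comparison principle. If the restriction of $F$ to a spacelike hypersurface of mean curvature $H$ has an interior maximum, then $H\leq\MC[\phi]$ at that point. At an interior minimum, $H\geq\MC[\phi]$.

\begin{remark}[Rescaled charts]\label{remrescale}
For $\theta_0\in\cut$ and $\e>0$ set $(u,x,\theta)=(\e U,\e X,\theta_0+\e\Theta)$. On compact subsets of $\{X>0\}$ we have, in every $C^k$ norm and uniformly in $\theta_0$,
$$g=g_0+O(\e),\qquad g_0:=X^{-2}\left(2\,dU\,dX+|d\Theta|^2\right),$$
where $|\cdot|$ is given by $\gamma$ at $\theta_0$. In the variables $R=1/X$, $Y=R\Theta$, $U'=U+R|\Theta|^2/2$, one finds $g_0=-2\,dU'dR+|dY|^2$. Thus $g_0$ is the future $\{R>0\}$ of a null hyperplane of $\mathbb L^{n+1}$, and it is future complete. The set $\{U=aX\}$ is the hyperboloid $2U'R-|Y|^2=2a$, of mean curvature $(2a)^{-1/2}$.
\end{remark}

\section{A priori estimates}

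In this section $H\in C^\infty(\bM)$ is positive on $\I$. All our barriers belong to the family
$$\phi_{a,\lambda}:=\frac{ax}{1-\lambda x}.$$

\begin{lemma}\label{lembarrier}
Assume $\bg^{xx}=O(x^3)$. Let $\K\subset\bM$ be compact and let $u_1>0$. There are $x_0,c>0$ such that, on $\K\cap\{0<x\leq x_0\}$, the level sets of $u-\phi_{a,\lambda}$ are spacelike and satisfy the stated bound in each of the following cases:
\begin{itemize}
\item[a)] $|\MC[\phi_{a,\lambda}]|\leq c\,a^{-1/2}$ for all constants $a\geq1$, $\lambda>0$, at the points where $0<\phi_{a,\lambda}\leq u_1$;
\item[b)] $\MC[\phi_{a,0}]\geq\frac12(2a)^{-1/2}$ for all constants $a\in(0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\bg^{ux}=m$, $\bg^{xx}=x^3W$, $\bg^{xA}=xW^A$. Set $\phi=\phi_{a,\lambda}$, $\zeta=1-\lambda x\in(0,1]$ and $\eta=x^3\phi_x$. Then
$$\phi_x=\frac a{\zeta^2},\qquad \eta=\frac{x\phi^2}{a},\qquad 0\leq\zeta x\,\partial_x\eta=\eta\,(3\zeta+2\lambda x)\leq3\eta .$$
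In both cases $\eta=O(x)$, uniformly in $a$ and $\lambda$. Hence $Q=2\phi_x(m-W\eta/2)>0$ for small $x_0$, and
$$\bar\nu=\frac1{\sqrt{2a}}\left(\frac\phi x\,\rho_1\,\partial_u-\zeta\rho_2\,\partial_x+\phi\,\rho^A\partial_A\right),\qquad(\rho_1,\rho_2,\rho^A):=\frac{(m,\ m-W\eta,\ W^A)}{\sqrt{m-W\eta/2}} .$$
With $J=|\det\bg|^{1/2}$, formula \eqref{meancurv} gives
$$n\sqrt{2a}\;\MC[\phi]=(n\zeta+\lambda x)\rho_2+\frac{\phi\,\partial_u(J\rho_1)-\zeta x\,\partial_x(J\rho_2)+x\phi\,\partial_A(J\rho^A)}{J}.$$
Now $\rho_2=1+O(x)$, and the fraction is $O(\phi)+O(x)$, uniformly in $a$ and $\lambda$. Both claims follow.
\end{proof}

\begin{proposition}\label{propupper}
Let $\K\subset\bM$ be compact and let $a_0,\delta>0$. There are $c_1,x_1>0$ with the following property. Let $\bSig\subset\K$ be a weak slice with cut $\cut$. Assume that each of its points with $0<x<\delta$ and $u>a_0x$ is an interior point, near which $\bSig$ is smooth, spacelike and of mean curvature $H$. Then
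$$0\leq u\leq c_1x\qquad\text{on }\bSig\cap\{x\leq x_1\}.$$
\end{proposition}

\begin{proof}
The lower bound follows from \eqref{pastcut}. For the upper bound we may assume $\bg^{xx}=O(x^3)$, by Lemma \ref{lemcoord}. For small $x_0<\delta$ we have $u\leq u_1$ and $H\geq h_0>0$ on $\K\cap\{x\leq x_0\}$, and Lemma \ref{lembarrier} applies. Choose $a\geq\max\{1,a_0\}$ with $c\,a^{-1/2}<h_0$, and let $\lambda=1/x_0$.

On $\bSig\cap\{x<x_0\}$ the function $F=u-\phi_{a,\lambda}$ vanishes on $\cut$ and tends to $-\infty$ as $x\to x_0$. At a positive maximum we would have $a_0x<\phi_{a,\lambda}<u\leq u_1$, and hence $H\leq\MC[\phi_{a,\lambda}]<h_0$. This is impossible, so $F\leq0$. We take $x_1=x_0/2$ and $c_1=2a$.
\end{proof}

From now on $a=a(\theta)$ denotes the function $\frac12H^{-2}|_\cut$.

\begin{proposition}\label{propsharp}
Near $\cut$, every $H$-slice $\bSig$ is a graph $u=ax+v(x,\theta)$, with
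\begin{equation}\label{weighted}
|\partial^\alpha v|\leq c_\alpha\,x^{2-|\alpha|}\qquad\text{for every multi-index }\alpha .
\end{equation}
\end{proposition}

\begin{proof}
\step1 There are $c_0,c_1>0$ such that $c_0x\leq u\leq c_1x$ on $\bSig$ near $\cut$.

Again we may assume $\bg^{xx}=O(x^3)$. Proposition \ref{propupper} gives $0\leq u\leq c_1x$. Moreover $u>0$ for small $x>0$, because at a zero of $u$ the tangent space would be the null hyperplane $\ker du$. Fix $x_0$ small, as in Lemma \ref{lembarrier}. Choose $c_0\in(0,1]$ such that $u\geq c_0x$ on the compact set $\bSig\cap\{x=x_0\}$ and $\frac12(2c_0)^{-1/2}>\max_{\bSig}H$. By Lemma \ref{lembarrier} b), $u-c_0x$ has no negative minimum on $\bSig\cap\{x\leq x_0\}$.

\step2 We have $u=ax+O(x^2)$ on $\bSig$.

Choose $\mu_+\in(0,1)$ and $\mu_-<0$ with $a/(1-\mu_+)\geq c_1$ and $a/(1-\mu_-)\leq c_0$. For small $x_2$ let $\lambda=\mu_\pm/x_2$, and consider $\phi^\pm=\phi_{a(\theta),\lambda}$ on $\{0\leq x\leq x_2\}$. By Step 1, $\phi^-\leq u\leq\phi^+$ on $\bSig$ at $x=0$ and at $x=x_2$.

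The following bounds are uniform in $x_2$. The function $\phi^\pm_x$ lies between two positive constants, $\phi^\pm_A$, $\phi^\pm_{AB}$ and $x\phi^\pm_{xA}$ are $O(x)$, and $x\phi^\pm_{xx}=2\lambda x\,\phi^\pm_x/(1-\lambda x)$ is bounded. So \eqref{meancurv} and \eqref{atscri} yield
$$\MC[\phi^\pm]=\frac1{\sqrt{2a}}\left(1-\frac{n-1}{n}\,\frac{\mu_\pm}{x_2}\,x\right)+O(x).$$
On the other hand $H=(2a)^{-1/2}+O(x)$ on $\bSig$, by Step 1. If $x_2$ is small, then $\MC[\phi^+]<H<\MC[\phi^-]$ on $\bSig\cap\{0<x\leq x_2\}$. The comparison principle gives $\phi^-\leq u\leq\phi^+$ there.

\step3 Derivatives.

By Remark \ref{remproj}, with $T=\partial_u-\partial_x$ near $\cut$, the set $\bSig$ is a graph over $\{0\leq u+x<y_0\}\times\cut$ for some $y_0>0$. In the rescaled charts it lies within $O(\e)$ of the hyperboloid $\{U=a(\theta_0)X\}$, by Step 2. Lemma \ref{lemconv}, applied to any sequence of charts with $\e\to0$ and $\theta_0$ convergent, shows that the convergence is smooth. Hence the tangent spaces of $\Sigma$ tend to $\ker(du-a\,dx)$ at $\cut$, and $\bSig$ is a $C^1$ graph $u=ax+v$ near $\cut$.

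In each rescaled chart, $\e^{-1}v$ is $O(\e)$. It solves a linear uniformly elliptic equation whose coefficients are bounded and whose right-hand side is $O(\e)$, in every $C^k$. By the Schauder estimates it is $O(\e)$ in every $C^k$, which is \eqref{weighted}.
\end{proof}

\section{Proof of Theorem \ref{teoreg}}

Let $\W^s$ be the space of functions $w$, defined for small $x>0$, with $\partial^\alpha w=O(x^{s-|\alpha|})$ for all $\alpha$. Let $\A^s$ be the space of those with $(x\partial_x)^j\partial_\theta^\alpha w=O(x^s)$ for all $j,\alpha$. By Proposition \ref{propsharp}, $v\in\W^2$.

Dividing the equation $\MC[ax+v]=H$ by $A^{xx}$, we obtain
\begin{equation}\label{fuchs}
xv_{xx}+G(x,\theta,\xi(v))=0,\qquad \xi(v):=(v,\,v_x,\,v_A,\,xv_{xA},\,xv_{AB}).
\end{equation}
The function $G$ is smooth near $\{x=0,\ \xi=0\}$, and \eqref{atscri} gives
\begin{equation}\label{propG}
G(0,\theta,0)=0,\qquad \frac{\partial G}{\partial v_x}(0,\theta,0)=-n .
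\end{equation}
Let $L$ be the linearization of \eqref{fuchs} at $v$. In the rescaled charts $xL$ is uniformly elliptic, with coefficients bounded in every $C^k$. Since $\xi(v)\in\W^1$,
\begin{equation}\label{indicial}
Lx^s=x^{s-1}\left(s(s-n-1)+O(x)\right).
\end{equation}

\step1 If $w\in\W^1$ and $Lw\in\W^1$, then $w\in\W^2$.

By \eqref{indicial} and $n\geq2$, we have $Lx^2\leq-x$ and $Lx^{1/2}<0$ on some set $\{0<x\leq x_3\}$. For large $k$, the functions $\psi=kx^2\pm w$ satisfy $L\psi<0$ there, and $\psi\geq0$ at $x=x_3$. Also $\psi/x^{1/2}\to0$ as $x\to0$. If $\psi/x^{1/2}$ had a negative minimum $-\mu$, then $\psi+\mu x^{1/2}$ would be a nonnegative strict supersolution with an interior zero. This is impossible, so $|w|\leq kx^2$. The Schauder estimates in the rescaled charts give the claim.

\step2 We have $v\in\A^2$.

Let $Z^k$ stand for any product of $k$ smooth vector fields on $\cut$. We show by induction that $Z^kv\in\W^2$. If this holds for all orders $j<k$, then $Z^kv\in\W^1$ and $\xi(Z^jv)\in\W^1$. Apply $Z^k$ to \eqref{fuchs}. Besides $L(Z^kv)$, two kinds of terms appear. One is the derivative of $G$ in its explicit variable $\theta$, which belongs to $\W^1$ by \eqref{propG}. The others, commutators included, are products of elements of $\W^0$ with at least one component of some $\xi(Z^jv)$, $j<k$. Hence $L(Z^kv)\in\W^1$, and Step 1 applies.

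\step3 The expansion.

Write \eqref{fuchs} as $xv_{xx}-nv_x=\mathcal R(v)$, with $\mathcal R(v):=-G(x,\theta,\xi(v))-nv_x$. If $P\in\A^2$, then
\begin{equation}\label{lipR}
v-P\in\A^s\quad\Longrightarrow\quad\mathcal R(v)-\mathcal R(P)\in\A^s .
\end{equation}
Indeed, the only component of $\xi(v-P)$ which may fail to be in $\A^s$ is $(v-P)_x\in\A^{s-1}$, and its coefficient lies in $\A^1$ by \eqref{propG}.

Next, suppose that $w$ vanishes at $x=0$ and $xw_{xx}-nw_x=f\in\A^s$, with $s>0$. Integrating $(x^{-n}w_x)_x=x^{-n-1}f$, we find $w\in\A^{s+1}$ if $s<n$. If $s>n$, we find $w-c(\theta)x^{n+1}\in\A^{s+1}$ for some smooth $c$. For $f=x^j$, a particular solution is
$$\frac{x^{j+1}}{(j+1)(j-n)}\quad\text{if }j\neq n,\qquad\qquad\frac{x^{n+1}\log x}{n+1}\quad\text{if }j=n.$$

Now let $s$ be half an odd integer, and suppose that $v-P\in\A^s$, where $P$ is a polynomial in $x$, divisible by $x^2$, with coefficients in $C^\infty(\cut)$. This holds for $s=3/2$ and $P=0$. The function $\mathcal R(P)$ is smooth and vanishes at $x=0$, so \eqref{lipR} gives
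$$\mathcal R(v)-\sum_{1\leq j<s}f_j(\theta)x^j\in\A^s,$$
with smooth $f_j$ which do not depend on $s$. If $s<n$, the above formulas improve $s$ to $s+1$. When $s=n+\frac12$ they give \eqref{expansion}, with $\Ob=f_n/(n+1)$. If $\Ob\equiv0$, the iteration continues for all $s$, and $v$ is smooth up to $x=0$. The remaining claims follow from \eqref{expansion} and \eqref{atscri}. \qed

\section{Proof of Theorem \ref{teoexist}}

For small $\e>0$ let $S_\e:=\bS\cap\{x\geq\e\}$. The generators of $\I$ are inextendible and miss $S_\e$. Therefore the closed set $D(S_\e)\subset D(\bS)$ is contained in $M$.

\step1 There are a compact set $\K\subset\bM$ and achronal graphs $\Sigma_\e\subset\K\cap D(S_\e)$ over $S_\e$, with boundary $\partial S_\e$, whose interiors are smooth, spacelike and of mean curvature $H$.

Under i) this is Theorem \ref{teobartnik} a), with $\K=D(\bS)\cap\bM$. Assume ii), and set
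$$\K:=D^-(\bS)\cup\{\exp_p(s\nu);\ p\in S,\ 0\leq s\leq\ell\}.$$
The metric $g_0$ of Remark \ref{remrescale} is future complete. By continuous dependence, the normal geodesic from a point $p$ near $\cut$ stays within coordinate distance $O(x(p))$ of $p$ for $s\leq\ell$. Hence $\K$ is compact. Let $\K_\e\subset\K\cap M$ be the compact set defined in the same way from $S_\e$.

Since $D^+(S_\e)$ need not be compact, we modify the spacetime in the future of $\K_\e$. By \cite{BeSa1} we can write $M=\R\times P$ and $g=-\beta\,dt^2+g_t$, with $t$ a Cauchy time function and $t<0$ on $\K_\e$. Let $P'\subsetneq P$ be the projection of $S_\e$. Increase $\beta$ on a compact subset of $\{t>1\}$, so much that every point of $\{3\}\times P'$ is joined to $\{2\}\times(P\setminus P')$ by a timelike curve. The new metric $\hat g$ is globally hyperbolic and $S_\e$ is still acausal. Its domain of dependence for $\hat g$ lies in $D(S_\e)\cap\{t\leq3\}$, so it is compact.

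Choose a smooth $\hat H\geq H$ which equals $H$ on $\{t\leq0\}$ and exceeds the $\hat g$-mean curvature of the level sets of $t$ on $\{t\geq1\}$. Let $\Sigma_\e$ be given by Theorem \ref{teobartnik} a) for $\hat g$ and $\hat H$. Comparison at a maximum of $t$ shows that $\Sigma_\e\subset\{t<1\}$, where $\hat g=g$.

Let $L=d(p,q)$ be the maximum of $d$ on $S_\e\times\Sigma_\e$, and suppose $L>0$. Both hypersurfaces are achronal and they have the same boundary, so $p$ and $q$ are interior points. By \eqref{secondvar}, $H(q)L\leq\hat H(q)L\leq1$. Since $q\in D^+(S_\e)$, we have $L=d(S,q)$, and ii) gives $L\leq\ell$. Thus each point of $\Sigma_\e\cap I^+(S_\e)$ is reached from the interior of $S_\e$ by a maximizing, hence normal, geodesic of length at most $\ell$. It follows that $\Sigma_\e\subset\K_\e$, where $\hat H=H$.

\step2 Passage to the limit.

No point of $D(S_\e)$ is causally related to $\bS\setminus S_\e$. So $\Sigma_\e\cup(\bS\setminus S_\e)$ is a weak slice contained in $\K$. Along a sequence $\e\to0$, these graphs converge uniformly to an achronal graph $\bSig\subset\K\cap D(\bS)$ over $\bS$, with boundary $\partial\bS$.

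Choose $a_0$ such that $u\leq a_0x$ on $\bS$ near $\cut$. Proposition \ref{propupper} applies with constants independent of $\e$, and it gives $\bSig\cap\I=\cut$. Hence $\bSig$ is a weak slice. By Lemma \ref{lemnonull} it is an acausal $H$-slice.

\step3 Uniqueness.

Let $H$ be constant, assume the strong energy condition, and let $\bSig_1,\bSig_2$ be $H$-slices with boundary $\partial\bS$. They are acausal by Lemma \ref{lemnonull}, and they have the same projection by Remark \ref{remproj}. If they differ, then, up to exchanging them, $L:=\sup_{\Sigma_1\times\Sigma_2}d\in(0,\infty]$. Take a maximizing sequence $(p_j,q_j)$, converging to $(p,q)\in\bSig_1\times\bSig_2$. Then $q\in J^+(p)$.

If $q\in M$, then $p\in M$ and $d(p,q)=L$. Neither point lies on $\Gamma$, by achronality. So \eqref{secondvar} gives $H\leq H/(1+LH)$, which is false.

If $q\in\cut$, then $p=q$ because $\bSig_1$ is acausal. Write $\Sigma_1=\{u=ax+v_1\}$ and $F=u-ax-v_1$. By Proposition \ref{propsharp}, $F$ is $C^1$ with $\bg$-timelike gradient near $q$, and $F(q_j)=O(x(q_j)^2)$, while $F(p_j)=0$. Causal curves from $p_j$ to $q_j$ stay near $q$, so their coordinate length is $O(x(q_j)^2)$. Their $g$-length is then $O(x(q_j))$, which contradicts $L>0$. \qed

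\section{Proof of Theorem \ref{teofol}}

\step1 Every cut $\cut'$ bounds a slice without inner boundary.

By \cite{BeSa2}, a compact acausal spacelike hypersurface with boundary extends to a smooth spacelike Cauchy hypersurface of $\tM$. Let $P$ extend the given slice $\bS$, with cut $\cut$, and let $P'$ extend a thin collar of $\cut'$. Each of them meets every generator once, so $P\cap\I=\cut$ and $P'\cap\I=\cut'$. As they are connected, $P\cap\bM=\bS$, and every component of $\bS{}':=P'\cap\bM$ meets $\cut'$. A $T$-line which meets $\bS{}'$ but not $\bS$ crosses $\I$ in the compact set $J^+(\cut')\cap J^-(\cut)$. Hence the closed set $\pi(\bS{}')$ is compact, and $\bS{}'$ is a slice.

\step2 If $\bS$ is a slice without inner boundary, then $D^-(\bS)$ is compact.

The past Cauchy horizon $\mathcal N$ of $\bS$ is closed and disjoint from $I^-(\cut)$. Moreover $\mathcal N\setminus\cut$ is a topological hypersurface of $M$, ruled by null geodesics which end on $\cut$ orthogonally \cite[Sect. 6.5]{HE}. These are the geodesics which rule $\{u=0\}$ near $\I$. For small $x_0$ their future expansion on $\{u=0,\ x=x_0\}$ is positive, since the area element is $x^{1-n}$ times a smooth positive density. By past completeness and the Raychaudhuri equation, they reach a focal point within a uniformly bounded affine distance to the past. After that they enter $I^-(\cut)$. Thus $\mathcal N$ is compact.

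The set of points of $S$ whose $T$-line meets $\mathcal N$ is therefore closed and open. By \eqref{pastcut} it contains all points near $\cut$, so it is all of $S$. Hence $D^-(\bS)$ is the compact region between two graphs.

Theorem \ref{teoexist} ii), with $\ell=1/H$, now gives the first assertion. For the second we may assume that $\cut_s$ moves to the future as $s$ increases.

\step3 The hypersurfaces $\Sigma_s$ depend smoothly on $s$, with positive normal speed.

We argue near $s=0$. The construction in Lemma \ref{lemcoord} gives adapted coordinates for $\cut_s$ which depend smoothly on $s$, with the same function $x$ and the same $\theta$ on $\I$. Let $\Psi_s$ be a smooth family of diffeomorphisms of $\tM$, preserving $x$ and with $\Psi_0=\mathrm{id}$, which near $\cut_0$ identifies the coordinates of $\cut_0$ with those of $\cut_s$.

Near infinity we measure H\"older norms on $\Sigma_0$ in the rescaled charts. In these charts the hypersurface $\Sigma_0$, the field $xT$, the metrics $\Psi_s^*g$ and their $s$-derivatives are uniformly bounded in every $C^k$. Move each $q\in\Sigma_0$ along the flow of $xT$ for the time $\psi(q)$. The mean curvature of the resulting hypersurface for $\Psi^*_sg$ defines a smooth map of $(s,\psi)$, from a neighborhood of zero in $\R\times C^{2,\alpha}$ to $C^{0,\alpha}$. Its derivative in $\psi$ at zero is $\psi\mapsto\frac1n\mathcal J(w\psi)$, where
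$$\mathcal J:=\Delta-|A|^2-\Ric(\nu,\nu),\qquad w:=-g(xT,\nu),$$
and $A$ is the second fundamental form. The function $w$ lies between positive constants, and $|A|^2+\Ric(\nu,\nu)\geq nH^2$.

The operator $\mathcal J:C^{2,\alpha}\to C^{0,\alpha}$ is onto, by exhaustion, the maximum principle and the Schauder estimates. It is injective because $x^{-\delta}$ is a proper supersolution for small $\delta>0$, the derivatives of $\log x$ being bounded. The implicit function theorem gives a smooth family of solutions. Their images under $\Psi_s$ have cuts $\cut_s$ and are acausal by Remark \ref{remacausal}. By uniqueness they are the $\Sigma_s$.

The normal speed $f$ of this family solves $\mathcal Jf=0$. On $\cut_0$ the velocity of $\Psi_s$ is $b\,\bar\nabla x$ with $b>0$, and $\bar\nu(x)=-H$. Hence $f=(bH+o(1))/x\to+\infty$ at infinity, and $f>0$ by the maximum principle.

\step4 Conclusion.

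Consider a $T$-line which meets $M$. By Step 1 and Remark \ref{remproj}, it meets $\Sigma_s$ unless it crosses $\I$ at or before $\cut_s$. So it meets $\Sigma_s$ for $s$ in an interval, and by Step 3 the intersection point moves with positive speed. Thus the $\Sigma_s$ are disjoint and smoothly foliate an open set. Since $I^-(\cut_s)\subset I^-(\Sigma_s)$, we also see that each point of $M$ lies in exactly one of $I^-(\Sigma_s)$, $\Sigma_s$, $I^+(\Sigma_s)$.

Let $p\in I^-(\I)$. The sets $\Lambda_\pm:=\{s;\ p\in I^\pm(\Sigma_s)\}$ are open and disjoint, and $\Lambda_-\neq\emptyset$. By past completeness there is $p'$ with $d(p',p)>1/H$. As $J^+(p')\cap J^-(\cut_0)$ is compact, $J^+(p')$ misses $\cut_s$ for $s$ sufficiently negative. For such $s$ the set $J^+(p')\cap\Sigma_s$ is compact, and \eqref{secondvar} gives $d(p',\Sigma_s)\leq1/H$. This forces $s\in\Lambda_+$. Since $\R$ is connected, some $s$ belongs to neither set, and then $p\in\Sigma_s$. \qed

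\section{Proof of Theorem \ref{teolog}}

Under our hypotheses there are Bondi-Sachs coordinates $(u,r,\theta)$, with $x=1/r$ and $\cut=\{u=x=0\}$; see \cite{CMS,MW} and \cite[Sect. 4]{BT}. In these coordinates
$$g=-Ve^{2\beta}du^2-2e^{2\beta}du\,dr+r^2h_{AB}(d\theta^A-U^Adu)(d\theta^B-U^Bdu),\qquad\det h=\det\mathring h,$$
where $\mathring h$ is the round metric, with connection $D$. The coefficients are smooth in $(u,x,\theta)$, and the vacuum equations give
\begin{equation}\label{bondi}
\begin{gathered}
h=\mathring h+x\sigma+O(x^2),\qquad V=1+O(x),\qquad U^A=-\tfrac12x^2D_B\sigma^{AB}+O(x^3),\\
\beta=b\,x^2+O(x^4),\qquad b:=-\tfrac1{32}|\sigma|^2 .
\end{gathered}
\end{equation}
The cubic term of $\beta$ is absent because smoothness forces the quadratic term of $h$ to be pure trace. The nonzero components of $\bg^{-1}$ are
$$\bg^{ux}=e^{-2\beta},\qquad\bg^{xx}=x^2Ve^{-2\beta},\qquad\bg^{xA}=U^Ae^{-2\beta},\qquad\bg^{AB}=h^{AB},$$
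so the coordinates are adapted. The volume density is $e^{2\beta}(\det\mathring h)^{1/2}$.

Let $\phi$ be as in \eqref{expansion}, and set $p:=\phi_x$,
$$Z:=\left(2p-x^2Vp^2-2pU^A\phi_A-e^{2\beta}h^{AB}\phi_A\phi_B\right)^{-1/2},\qquad Y:=e^\beta Z\left(1-x^2Vp-U^A\phi_A\right).$$
By \eqref{meancurv}, on $\{u=\phi\}$ we have
\begin{equation}\label{eqbondi}
3He^{2\beta}=3Y-x\,\partial_xY+x\,\partial_u(e^\beta Zp)+x\,D_A\!\left(e^\beta Z\,(pU^A+e^{2\beta}h^{AB}\phi_B)\right).
\end{equation}
Let $y(x,\theta)$ be the restriction of $Y$ to $\{u=\phi\}$, so that $\partial_xY=y_x-p\,\partial_uY$. At $x=0$ we have $p=a=\frac12H^{-2}$ and $Z=H$.

Since $a$ is constant, $\phi_A=O(x^2)$, and \eqref{eqbondi} gives $3y-xy_x=3H+O(x^2)$. Thus $y$ has no linear term. This means $\phi_2=0$, so in fact $\phi_A=O(x^3)$.

In what follows $b$, $b_u$ and $\sigma$ are evaluated at $u=0$. From \eqref{bondi} we get $\partial_uZ=O(x^3)$, and, modulo $O(x^4)$,
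$$e^{2\beta}=1+2b\,x^2+2a\,b_ux^3,\qquad xp\,\partial_uY=x\,\partial_u(e^\beta Zp)=aH\,b_u\,x^3 .$$
The last term of \eqref{eqbondi} is $-\frac12aHx^3D^AD^B\sigma_{AB}+O(x^4)$. Therefore
\begin{equation}\label{eqy}
3y-xy_x=3H+6Hb\,x^2+aH\left(4b_u+\tfrac12D^AD^B\sigma_{AB}\right)x^3+O(x^4).
\end{equation}
On the other hand $\partial Z/\partial p=-H^3$ at $x=0$. So by \eqref{expansion}, $y$ is the sum of a cubic polynomial in $x$, of $-4H^3\Ob\,x^3\log x$, and of an element of $\A^{7/2}$. The operator $3-x\partial_x$ annihilates $x^3$ and maps $x^3\log x$ to $-x^3$. Hence the coefficient of $x^3$ on the left of \eqref{eqy} is $4H^3\Ob$. Since $4b_u=-\frac14\sigma^{AB}N_{AB}$, we obtain \eqref{obstruction}.

By the supertranslation law \cite{MW,BT}, the cut $\{u=f(\theta)\}$ has shear
$$\sigma_{AB}(f(\theta),\theta)-2D_AD_Bf+(\Delta f)\mathring h_{AB}.$$
The first variation of $E$ at $f=0$ is thus
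$$\delta E(f)=2\int_{\mathbb S^2}f\left(\sigma^{AB}N_{AB}-2D^AD^B\sigma_{AB}\right)=-64H^4\int_{\mathbb S^2}f\,\Ob .$$
The last assertion now follows from Theorem \ref{teoreg}. \qed

\end{document}
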